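\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithmic}
\usepackage{algorithm}
\usepackage[margin=1in]{geometry}

\title{Streaming Euclidean Minimum-Cost Matching in\\ Quasi-Polylogarithmic Space via Bucketing-Based Sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator*{\E}{{\bf E}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
In a dynamic geometric stream, points of $\{1,\dots,\Delta\}^d$ are inserted and deleted, and the cost of an optimization problem on the final point set must be estimated from a small summary.
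Minimum-cost perfect matching is one of the problems with which Indyk introduced this model in 2004.
He gave an $O(\log\Delta)$-approximation. To our knowledge, no constant approximation in $\Delta^{o(1)}$ space has been found since, even in the plane.

We give a one-pass $(1\pm\eps)$-approximation which uses $2^{(\log\log\Delta)^{O(1)}}$ bits, for every fixed $\eps>0$ and every fixed dimension.
The summary is a \emph{bucketing-based sketch}, a structure which Epasto, Mahdian, Mirrokni and Zhong designed for clustering and coverage in sliding windows.
We show that such a sketch can simulate a few rounds of local computation, and that $(\log\log\Delta)^{O(1)}$ rounds suffice to find a nearly optimal matching.
\end{abstract}

\section{Introduction}
Large point sets change over time, and often they cannot be stored.
The \emph{dynamic geometric streaming model} of Indyk~\cite{Ind04} describes this situation.
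Points of a discrete Euclidean space are inserted and deleted, and after one pass the algorithm must estimate the optimal cost of a problem on the remaining points.
Indyk studied minimum spanning tree, facility location, $k$-median and minimum-cost matching.
In the plane, $(1\pm\eps)$-approximations in polylogarithmic space were later found for minimum spanning tree~\cite{FIS08}, $k$-median with fixed $k$~\cite{FS05} and facility location~\cite{CLMS13}.
See~\cite{CJKV22} for an account of the area.

Matching has not followed.
Indyk's algorithm counts the cells of a randomly shifted quadtree which contain an odd number of points.
An edge of the optimal matching may be charged on every level, and so a factor of $\log\Delta$ is lost.
It is hard to avoid this loss by sampling, because the scales interact.
Two distant points can be matched cheaply through an alternating path of many tiny edges, and whether such a path exists depends on all the scales in between.

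In this work, we remove the loss at the price of quasi-polylogarithmic space.
We start from the bucketing-based sketches of Epasto, Mahdian, Mirrokni and Zhong~\cite{EMMZ22}.
Such a sketch passes the data through random filters and sends what remains to buckets.
One sketch is kept for each guess of the optimum, all have the same space budget, and the smallest guess which fits the budget is decoded.

\paragraph{Notation and Preliminaries}
Let $[\Delta]=\{1,\dots,\Delta\}$, where $\Delta$ is a power of two.
We write $|x|$ for the Euclidean norm, and $|J|$ for the total length of an edge set or a walk $J$.
For a set $X$ of even size, $\OPT(X)$ is the minimum length of a perfect matching of $X$.
The stream defines a multiset of even size.
Equal points can be matched to each other in an optimal solution, so its cost is $\OPT(X)$, where $X$ is the set of points of odd multiplicity.
Thus every update toggles one point of $X$.
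By the triangle inequality, any collection of segments whose set of odd-degree endpoints is $X$ has length at least $\OPT(X)$.

The dimension $d$ and the accuracy $\eps\le 1/100$ are fixed.
Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ may depend on both, and $o(\cdot)$ refers to $\Delta\to\infty$.
We assume that $\Delta$ is large, since otherwise $X$ can be stored.

We translate the input by a uniformly random vector of $\{0,\dots,\Delta-1\}^d$.
It then lies in the \emph{top cell} $\top=\{0,\dots,2\Delta-1\}^d$.
A \emph{cell} is a dyadic subcube $C$ of $\top$.
It has side $s_C\in\{1,2,4,\dots,2\Delta\}$, and its smallest point is its \emph{corner} $c(C)$.
We set
\[
L=\log_2\Delta+2,\qquad u=\lceil\log_2L\rceil,\qquad \zeta=L^{-3d-2},
\]
so that $L$ is the number of levels.
A function $f$ on lattice points is \emph{$K$-regular} if $\sum_{v\in C}|f(v)|\le Ks_C$ for every cell $C$.

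\subsection{Our Results and Comparison to Prior Work}

\paragraph{Minimum-cost perfect matching.}
Our main result is the following.

\begin{theorem}[A simple version of Theorem~\ref{thm:main}]
Fix $d\ge1$ and $\eps>0$.
There is a one-pass algorithm which, given a dynamic stream of points in $[\Delta]^d$, estimates the cost of a minimum perfect matching within a factor of $1\pm\eps$ with probability at least $0.9$.
Its space and update time are $2^{(\log\log\Delta)^{O(1)}}$.
\end{theorem}

The best earlier bound we know is the $O(\log\Delta)$-approximation in polylogarithmic space of~\cite{Ind04}.
For the bichromatic version, that is, the earth mover's distance, Andoni, Do Ba, Indyk and Woodruff~\cite{ABIW09} obtained an $O(1/\delta)$-approximation in the plane in $\Delta^{O(\delta)}$ space.
That is a different problem, and our theorem does not cover it.

Our result has two limitations.
The space is not polylogarithmic, and we do not determine whether it can be made so.
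Also, the decoding at the end of the stream obeys the space bound but uses exhaustive enumeration, so we make no claim about its running time.

\paragraph{Simulating local programs.}
Section~\ref{sec:framework} gives a general tool: a computation made of $D$ rounds of local steps and approximate sums can be simulated by a sketch whose size is exponential in $D$.
The filters, buckets, guesses and common budget come from~\cite{EMMZ22}.
So does the detection of heavy cells from sampled counts, which has earlier roots in~\cite{FS05,HSYZ18}.
Our buckets hold parities instead of recent points, and our filters are nested.
The change of model is necessary: in a sliding window, matching requires linear space (Appendix~\ref{sec:window}).

\paragraph{Other ideas we build on.}
Sampling cells together with their neighborhoods is from~\cite{FIS08}.
Our initial solution is the quadtree solution of~\cite{Ind04}, and cutting out a cell by patching its boundary follows~\cite{Aro98}.
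Saks and Seshadhri~\cite{SS17} approximate a dynamic program by splitting it at sampled points.
Goldberg and Chen~\cite{GC18} solve optimal stopping by nested sampling whose depth does not depend on the horizon.
The two telescoping sums in Claim~\ref{cla:energy} are elementary relatives of the square sums of Jones~\cite{Jon90} and of Fefferman, Kenig and Pipher~\cite{FKP91}.
Running multiplicative weights at every state of a decision process is from~\cite{EKM09} (see also~\cite{AKLM21}), and its analysis uses the performance difference identity of~\cite{KL02}.

\subsection{High-Level Ideas of Matching via Bucketing-based Sketches}
This section is informal.
Suppose we want the sum of a $K$-regular function over a cell.
Walk down the quadtree and keep each child with probability $1/2$.
The surviving points give an unbiased estimate with small variance, and all their ancestors survive as well.
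The values being summed may themselves depend on earlier estimates.
Each layer of nesting multiplies the space by $(KL)^{O(1)}$.
A dynamic program over the quadtree has $L$ layers, which is far too many.

We use local search instead.
After heavy cells are cut out, the quadtree solution is $K$-regular for a polylogarithmic $K$.
If a solution is far from optimal, then it can be improved along curves which never come back close to themselves.
Such a curve can be described from the top down, by repeatedly inserting a point between two consecutive points.

The main observation is that this description is nearly predictable.
As the next point, propose a random point of the current solution near the midpoint of the last two.
Suppose the curve runs next to other strands of the solution and parts from them at some scale.
The proposal is likely to be wrong only if those strands carry a good share of the nearby mass.
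In that case the density around the curve drops by a constant factor.
This can happen only $O(\log K)$ times.
Hence a typical point of the curve needs a correction on only $u^{O(1)}$ of the $L$ levels.

We do not know where the corrections are, so we learn them by running multiplicative weights on all decisions at once.
The usual regret bound pays for every level.
But the second-order term at a decision is bounded by the probability of deciding wrongly, and hence by the potential function itself.
As a result, the number of iterations depends only on the description length of the corrections.
It is $u^{O(1)}$, and each iteration is one layer of sampling.

\section{A Framework for Simulating Local Programs}\label{sec:framework}
A cell is \emph{odd} if it contains an odd number of points of $X$.
Let $\mass(C)$ be the sum of $s_B$ over the odd cells $B\subseteq C$, and let $K_0=L^{d+2}$.
For each pair of cells $B\subseteq C$, let $\chi(C,B)$ be a bit which is $1$ with probability $s_B/s_C$.
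These bits are $4dL$-wise independent.
A cell $C$ is \emph{heavy} if at least $K_0/2$ odd cells $B\subseteq C$ have $\chi(C,B)=1$.
The \emph{record} of a cell says whether it is odd and whether it is heavy.
The \emph{leaders} are the top cell and the heavy cells.

\begin{lemma}[Heavy cells]\label{lem:heavy}
With probability $1-o(1)$, every heavy cell has $\mass(C)\ge K_0s_C/4$ and every other cell has $\mass(C)\le K_0s_C$.
\end{lemma}
\begin{proof}
We use the following bound~\cite{BR94}.
If $t\ge4$ is even and $Y$ is a sum of $t$-wise independent variables in $[0,1]$ with $\E Y=m$, then $\Pr[|Y-m|\ge a]\le8((tm+t^2)/a^2)^{t/2}$.
The count for $C$ has mean $m=\mass(C)/s_C$.
Take $t=4dL$, with $a=K_0/4$ if $m<K_0/4$ and $a=m/2$ if $m>K_0$.
In both cases the bound is at most $8(8t/K_0)^{t/2}\le8\cdot2^{-t}$.
There are at most $2^{dL}$ cells.
\end{proof}

\begin{definition}[Local program]\label{def:local}
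A local program runs on a leader $Q$ and attaches data to the cells inside $Q$.
Initially the data of a cell is its record.
The \emph{view} of a point $v\in Q$ is the data of all cells $B\subseteq Q$ with $\dist(v,B)\le L^4s_B$.
A round has two steps.
\begin{enumerate}
\item For every \emph{key} $y$, which is a string of $L^{O(1)}$ bits, and every $v\in Q$, the program computes a number $f_y(v)$ from $Q$, $y$, $v$ and the view of $v$.
\item For every key $y$ and cell $C\subseteq Q$, an \emph{answer} is attached to $C$. It is \emph{accurate} if it is within $\zeta s_C$ of $\sum_{v\in C}f_y(v)$.
\end{enumerate}
After the last round, the program computes an output $w_Q(v)\ge0$ from the view of each $v\in Q$.
Each evaluation uses $L^{O(1)}$ bits of workspace.
A fresh public seed of $L^{O(1)}$ random bits is revealed before each round and before the output.
The program has \emph{bound} $K$ if all $f_y$ and $w_Q$ are $K$-regular whenever the event of Lemma~\ref{lem:heavy} holds and all earlier answers are accurate.
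\end{definition}

Algorithm~\ref{alg:sketch} estimates the total output of such a program.
The admitted cells, the sampled pairs and the budget $S$ are specified in the proof below.
None of them depends on $X$.

\begin{algorithm}[ht]
\small
\caption{Bucketing-based Sketch for a Local Program}\label{alg:sketch}
\begin{algorithmic}[1]
\STATE For each guess $g\in\{1,2,4,\dots,2^{(d+2)L}\}$, keep a sketch with a one-bit bucket $(C,B)$ for each pair of cells $B\subseteq C$. Store it in compressed form, with room for $S$ nonzero buckets.
\FOR{each insertion or deletion of a point $x$, each guess $g$, and all cells $B\subseteq C$ containing $x$}
\STATE If $C$ is admitted for $g$ and $\chi(C,B)=1$, flip the bucket $(C,B)$ of sketch $g$.
\ENDFOR
\STATE Find the smallest $g$ whose sketch has at most $S$ nonzero buckets. It determines the record of every cell admitted for $g$.
\STATE Return $g\sum w_Q(v)$, summed over the pairs $(Q,v)$ sampled for $g$ in which $Q$ is a leader.
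\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:framework}
Consider a local program with $1\le D\le L$ rounds and bound $K\ge L$.
Algorithm~\ref{alg:sketch} has space and update time $K^{O(D)}$.
Its random bits determine an execution of the program on every leader, in which no answer depends on a later seed.
Let $W=\sum_Q\sum_vw_Q(v)$ be the total output.
Fix the translated set $X$ and a number $Z\le2^{(d+2)L}$ with $\mass(\top)\le L^2Z$.
Then with probability $1-o(1)$ both of the following hold:
\begin{enumerate}
\item all answers are accurate;
\item if $W\ge Z$, the algorithm returns a value in $(1\pm\eps)W$.
\end{enumerate}
\end{theorem}
\begin{proof}
Each family of coins below is $2L$-wise independent, and different families are independent.

We first define the answers.
In a \emph{trial}, every cell gets a fair coin.
A cell $A\subseteq C$ \emph{survives from $C$} if all cells $B$ with $A\subseteq B\subsetneq C$ have coin $1$.
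This has probability $s_A/s_C$.
The trial estimates $\sum_{v\in C}f_y(v)$ by $s_C$ times the sum over the points which survive from $C$.
This estimate is unbiased.
Group the pairs of points by the smallest cell $A$ containing both.
If $f_y$ is $K$-regular, the second moment is at most
\[
\sum_{A\subseteq C}\frac{s_C}{s_A}\Big(\sum_{v\in A}|f_y(v)|\Big)^2\le Ks_C\sum_{A\subseteq C}\sum_{v\in A}|f_y(v)|\le LK^2s_C^2 .
\]
An answer is the median of $L^{O(1)}$ averages of $\lceil4LK^2/\zeta^2\rceil$ trials each.
Thus a round uses $r=K^{O(1)}$ fresh trials.
Chebyshev's inequality, the Chernoff bound and a union bound over rounds, leaders, cells and keys give the first item.

Next we define the sampled pairs for a guess $g$.
For every cell $Q$, use a separate set of coins as follows.
Keep $Q$ with probability $\min(1,s_Q/g)$.
Keep a child $A$ of a kept cell with probability $1$ if $s_A\ge g$, and with probability $1/2$ otherwise.
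Then each $A\subseteq Q$ is kept with probability $\min(1,s_A/g)$.
The pair $(Q,v)$ is \emph{sampled} if the unit cell $v$ is kept.
The execution does not depend on these coins, so the estimate for $g$ has mean $W$.
Two terms are correlated only if they have the same $Q$ and their smallest common cell $A$ has $s_A<g$.
Hence the variance is at most
\begin{equation}\label{eq:variance}
\sum_Q\sum_{A\subseteq Q}\frac g{s_A}\Big(\sum_{v\in A}w_Q(v)\Big)^2\le gKLW ,
\end{equation}
and it is zero for $g=1$.

Now we define the admitted cells. Fix $g$ and $Q$.
For a set $\mathcal S$ of cells, let $N(\mathcal S)$ contain every cell $B\subseteq Q$ within distance $L^4s_B$ of a cell of $\mathcal S$ of the same side.
Let $\mathcal S_D$ be $N$ applied to the kept cells.
Let $\mathcal S_{t-1}$ be $N$ applied to the cells which survive from a cell of $\mathcal S_t$ in some trial of round $t$.
These sets are closed under taking ancestors inside $Q$, and $\mathcal S_{t-1}\supseteq\mathcal S_t$.
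Therefore the view of a sampled point lies in $\mathcal S_D$, and the answers of round $t$ at $\mathcal S_t$ need only earlier data at $\mathcal S_{t-1}$.
By induction, the records of $\mathcal S_0$ determine $w_Q(v)$ for all sampled $v$.

Suppose $\Pr[C\in\mathcal S_t]\le\gamma s_C/g$ for all $C$.
The trials of round $t$ are independent of $\mathcal S_t$.
So a given cell $A$ survives from some cell of $\mathcal S_t$ with probability at most $Lr\gamma s_A/g$.
Applying $N$ costs a further factor of $O(L^{4d})$.
It follows that $\Pr[C\in\mathcal S_0]\le\Gamma s_C/g$ with $\Gamma=K^{O(D)}$.
A cell is \emph{admitted} for $g$ if it lies in $\mathcal S_0$ for some $Q$.
This has probability at most $L\Gamma s_C/g$, and it can be tested in time $K^{O(D)}$ by following the definition.

Sketch $g$ thus has at most $L^2\Gamma\mass(\top)/g\le L^4\Gamma Z/g$ nonzero buckets in expectation.
Let $g^*$ be the largest power of two not exceeding $\max(1,Z/(KL^2))$, and let $S=\lceil L^7\Gamma K\rceil$.
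By Markov's inequality, sketch $g^*$ fits with probability $1-o(1)$.
If $W\ge Z$, then by~\eqref{eq:variance} the probability that some guess $g\le g^*$ errs by more than $\eps W$ is at most $\sum_{2\le g\le g^*}gKL/(\eps^2W)=O(1/L)$.
This gives the second item.

Finally, consider the space.
Number the buckets by integers $i\le2^{O(L)}$, and give them distinct nonzero names $x_i$ in a sufficiently large field of size $2^{O(L)}$ and characteristic two.
For each sketch, store $\sum x_i^j$ for $j=1,\dots,2S$, where the sums run over the nonzero buckets.
By the Vandermonde determinant, these sums distinguish all sets of at most $S$ buckets.
Store also $\sum z^i$ for a random field element $z$.
With probability $1-o(1)$, this fingerprint rejects the decoded set for every sketch which does not fit.
The last line of the algorithm is a recursion of depth $D$ which recomputes each answer when it is needed, and it also takes $K^{O(D)}$ space.
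\end{proof}

\section{Offline Improvement of a Join}\label{sec:offline}
Fix a cell $Q$ and let $\lambda=6\sqrt d/\eps$.
We work in the graph on the points of $Q$ which joins distinct points at distance at most $\lambda$.
For $a,b\in Q$ we define a path $P(a,b)$.
It is empty if $a=b$, and it is a single edge if $0<|a-b|\le\lambda$.
Otherwise, cut the segment $ab$ into $\lceil2|a-b|/\lambda\rceil$ equal parts and round the cut points to the lattice.
Then $|P(a,b)|\le(1+\eps)|a-b|$, and $P(a,b)$ has $O(s_C)$ vertices in any cell $C$.

For a set $Y\subseteq Q$ of even size, a \emph{$Y$-join} is an edge set whose set of odd-degree vertices is $Y$.
A shortest $Y$-join $J^*$ satisfies $\OPT(Y)\le|J^*|\le(1+\eps)\OPT(Y)$.
We call a join $K$-regular if its degree function is $K$-regular.

Throughout this section, $J$ is a $K$-regular $Y$-join with $K\ge1$ and $\log K=O(u^2)$.
We write $\mu(A)$ for the sum of the degrees in $J$ of the points of $A$.
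We are given estimates $\hat\mu(C)\ge0$ with $|\hat\mu(C)-\mu(C)|\le\zeta s_C$ for all cells $C\subseteq Q$.
The goal is to add closed walks to $J$ modulo two so that it becomes shorter.

\subsection{Improving Arcs}
An \emph{arc} is a walk $G=(p_0,\dots,p_n)$ in which some edges are \emph{marked}, such that
\begin{equation}\label{eq:arc}
|p_i-p_j|\ge\eps|i-j|\qquad\text{whenever }|i-j|<n .
\end{equation}
Let $\gain(G)$ be its marked length, minus its unmarked length, minus $|P(p_n,p_0)|$.

\begin{lemma}\label{lem:arcs}
There is a family of arcs of positive gain, with total length at most $4|J|$ and total gain at least $|J|-|J^*|-16\eps|J|$.
All marked edges in the family are distinct edges of $J$.
\end{lemma}
\begin{proof}
Split $J\triangle J^*$ into closed walks, and mark the edges of $J$.
The total length is at most $2|J|$, and the marked length minus the unmarked length is $|J|-|J^*|$.
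While some walk is nonempty, take a subwalk $G=(p_0,\dots,p_n)$ with $|p_n-p_0|<\eps n$ and with $n$ as small as possible.
One exists because the walk is closed, and it satisfies~\eqref{eq:arc} by minimality.
Put $G$ in the family, and replace it in the walk by the unmarked path $P(p_0,p_n)$.

Both $P(p_0,p_n)$ and $P(p_n,p_0)$ have length at most $2\eps n\le2\eps|G|$.
So each step shortens the walks by at least $|G|/2$.
The process therefore ends, and $\sum|G|\le4|J|$.
Every original or inserted edge ends up in exactly one arc.
Hence $\sum\gain(G)\ge|J|-|J^*|-4\eps\sum|G|$.
Discard the arcs whose gain is not positive.
\end{proof}

\subsection{A Game which Draws Closed Walks}\label{sec:game}
We now describe a one-player game.
At each \emph{node} the player chooses an \emph{action}.
The action may \emph{emit} paths and may create child nodes, all of which are then played.
A node is identified with its whole history, so the nodes form a forest.
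Let $k=u^7$.
The game also depends on two large constants $\kappa$ and $\beta$, which are fixed in the proof of Lemma~\ref{lem:target}.

Every node $h$ has an \emph{anchor} $a\in Q$, a \emph{size} $s=s(h)\ge1$ and a \emph{territory} $T(h)\subseteq\Z^d$.
Its \emph{fine cells} are the cells in $Q$ whose side is the largest power of two not exceeding $\max(1,s/L^3)$.
To \emph{round} a point is to move it to the corner of its fine cell.
This moves it by at most $ds/L^3$.
A \emph{nearby point} is a corner of a fine cell within distance $\kappa s$ of $a$.

A node may \emph{finish along a polygon} which has at most $k$ sides and length at most $\kappa s$.
It then emits $P(x,y)$ for every side $xy$ and has no children.
If $s\le L$, it may also \emph{claim} any set of sides which are distinct edges of $J$ with both endpoints in its territory.

\paragraph{Roots.}
For a cell $C\subseteq Q$, let $C^+$ be the union of the cells in $Q$ of side $s_C$ within distance $\kappa s_C$ of $C$.
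Let $\hat\mu(C^+)$ be the sum of their estimates.
The cell $C$ carries $\lfloor4\lambda\hat\mu(C^+)/s_C\rfloor$ \emph{roots}, each with anchor $c(C)$, size $s_C$ and territory $\Z^d$.
A root has three kinds of actions.
\begin{enumerate}
\item Do nothing. This is its \emph{default} action.
\item Finish along a closed polygon whose vertices are nearby points.
\item Choose nearby points $a'\ne b'$, emit $P(b',a')$, and create a link from $a'$ to $b'$ with territory $\Z^d$ and stretch $1$.
\end{enumerate}

\paragraph{Links.}
Every other node is a \emph{link} from its anchor $a$ to a point $b\ne a$.
It has size $s=\|a-b\|_1$ and a \emph{stretch} $\str(h)\ge1$.
It is \emph{live} if $s\ge10d$, $\str(h)\le\beta$, and $T(h)$ has at least $s^d/\kappa$ points within distance $\kappa s$ of $a$.

The \emph{window} of a live link is the union of the fine cells whose corners are within $\ell_1$ distance $s/10$ of $(a+b)/2$.
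Choose one of these cells with probability proportional to $\hat\mu$, or uniformly if all the estimates vanish.
Its corner $z$ is the \emph{pivot} of the link.
All pivots are drawn before the game is played.
A link has the following actions, the last two only if it is live.
\begin{enumerate}
\item Finish along a polygon from $a$ to $b$ whose inner vertices are nearby points. Finishing along the single side $ab$, without a claim, is called \emph{stopping}.
\item \emph{Split.} Create links from $a$ to $z$ and from $z$ to $b$. The first gets the points $y\in T(h)$ with $\langle y-z,b-a\rangle<0$, and the second gets the rest.
\item \emph{Branch.} Choose a polygon from $a$ to $b$ with nearby inner vertices and at most $\kappa$ sides, each of $\ell_1$ length in $(0,0.6s]$. Choose also between $1$ and $k$ nearby points, called \emph{sites}, and label each with a side. Create a link for each side. Each point of $T(h)$ goes to the label of its nearest site, with ties broken in a fixed way.
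\end{enumerate}
The default action is to split if the link is live, and to stop otherwise.
All children have stretch $\str(h)\cdot\sum_{h'}s(h')/s(h)$, where $h'$ ranges over the children.

A \emph{play} makes these choices from all roots.
Its \emph{gain} is the length of the claimed edges minus the length of all other emitted edges.

\begin{lemma}[Basic properties]\label{lem:basic}
The game has depth $O(L)$, and each node has $2^{O(u^8)}$ actions.
The roots have total size $O(L|J|)$.
Every play has the following properties.
\begin{enumerate}
\item The edges emitted at or below a node of size $s$ have total length $O(s)$, and they lie within distance $O(s)$ of its anchor.
\item Each root produces a closed walk which claims no edge twice. The degree function of this walk is $L^2$-regular.
\item Adding all emitted edges to $J$ modulo two gives an $O(L^3K)$-regular $Y$-join.
\end{enumerate}
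\end{lemma}
\begin{proof}
A child of a link has at most $0.6$ times its size, which bounds the depth and the distances.
There are $O(L^{3d})$ nearby points, and hence $L^{O(k)}$ actions.
If $C$ carries a root, then $\hat\mu(C^+)\le2\mu(C^+)$.
So the roots of $C$ have total size at most $8\lambda\mu(C^+)$, and this sums to $O(|J|)$ on each level.

The quantity $s(h)/\str(h)$ equals the sum of the same quantity over the children of a link $h$.
All stretches lie in $[1,\kappa\beta]$.
So the finishing links below a link of size $s$ have total size at most $\kappa\beta s$.
This proves the first item.

In the play of one root, two links have disjoint territories unless one is an ancestor of the other.
So no edge is claimed twice.
Now fix a cell $A$.
Consider the live links of this play which have size at least $s_A$ and at or below which an edge touching $A$ is emitted.
Among those with size in $[s,2s)$, each owns $\Omega(s^d)$ points within distance $O(s)$ of $A$, and each point is owned by at most two.
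So there are $O(1)$ in this range and $O(L)$ in all, and together they have $O(L)$ children.
Every emitted edge touching $A$ comes from the root or from the subtree of a link $h$ with two properties.
First, $h$ is a child of the root or of one of these live links.
Second, $h$ finishes or has size less than $s_A$.
The root and each such $h$ contribute $O(ks_A)$ to the degrees in $A$.
The total is $O(kLs_A)\le L^2s_A$.

For the last item, there are $O(LK)$ roots of size at least $s_A$ which can reach $A$, and each contributes at most $L^2s_A$.
The smaller roots which can reach $A$ have total size $O(LKs_A)$, and the first item bounds their contribution.
\end{proof}

\subsection{A Good Play with a Short Description}
A \emph{policy} gives each node a distribution over its actions.
The policy $\pi_0$ takes the default action with probability $1-1/L$, and a uniformly random action otherwise.
For a play $\sigma$ and a policy $\pi$, define
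\[
\Phi(\sigma,\pi)=\sum_{h\text{ reached by }\sigma}s(h)\ln\frac1{\pi(\sigma(h)\mid h)} .
\]

\begin{lemma}[Target play]\label{lem:target}
For suitable constants $\kappa$ and $\beta$, there is a play $\sigma$, depending on the pivots, which claims no edge twice and satisfies
\[
\E\gain(\sigma)\ge|J|-|J^*|-32\eps|J|,\qquad\E\Phi(\sigma,\pi_0)=O(u^{13}|J|).
\]
\end{lemma}

We first construct $\sigma$ and prove three claims about it.
The constants in the construction do not depend on $\kappa$ or $\beta$.
We take $\kappa$ large enough for all the actions below to be allowed.

Take the arcs of Lemma~\ref{lem:arcs}.
Send an arc with $n$ edges to the cell $C\ni p_0$ whose side is the largest power of two not exceeding $\min(n,s_Q)$.
By~\eqref{eq:arc} we have $n=O(s_Q)$, so $n=O(s_C)$ and the arc lies in $C^+$.
Its gain is positive, so it has at least $n/(2\lambda)\ge s_C/(2\lambda)$ marked edges.
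If $j\ge1$ arcs are sent to $C$, then $4\lambda\hat\mu(C^+)/s_C\ge2j-o(1)$.
Hence each arc can be given its own root.
All other roots do nothing.

If $n<k$, the root finishes along $p_0,\dots,p_n,p_0$ and claims the marked edges.
This earns exactly the gain of the arc.
From now on, fix an arc $G$ with $n\ge k$.
Since $|p_n-p_0|\ge\eps(n-1)-\lambda$, we have
\begin{equation}\label{eq:bilip}
\tfrac\eps2|i-j|\le|p_i-p_j|\le\lambda|i-j|\qquad\text{for all }0\le i,j\le n.
\end{equation}

Each link $h$ reached by $\sigma$ will stand for an interval $[t_a,t_b]$ of indices, of length $\ell=\ell_h=t_b-t_a$.
The endpoints of these intervals are called \emph{cuts}.
A cut $\tau$ receives a \emph{radius} $R\ge1$ when it is made, and the corresponding endpoint of the links is within distance $R/u$ of $p_\tau$.
An index is \emph{spoiled} at $h$ if its distance to some cut made by a proper ancestor of $h$ is at most the radius of that cut.

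The root makes the cuts $0$ and $n$, with radius $un/k$.
It creates the link from the rounding of $p_0$ to the rounding of $p_n$.
Each link follows the first rule below which applies.
\begin{enumerate}
\item Stop if more than half of its indices are spoiled, or if its interval has fewer than $\ell/L$ marked edges, or if $\str(h)>\beta$.
\item If $\ell\le k-2$, finish along $a,p_{t_a},\dots,p_{t_b},b$. Claim each marked edge whose two indices are unspoiled.
\item Let $R=u^2(\ell/L^3+1)$. Call the pivot $z$ \emph{good} if some index $\tau$ in the middle half of $[t_a,t_b]$ satisfies $|z-p_\tau|\le R/u$ and
\begin{equation}\label{eq:good}
\Big\langle\frac{p_t-z}{t-\tau},\frac{b-a}{|b-a|}\Big\rangle\ge\frac\eps4\qquad\text{for all }t\in[t_a,t_b]\text{ with }|t-\tau|>R.
\end{equation}
If the pivot is good, split, and make the cut $\tau$ with radius $R$.
\item Branch. Cut the interval into $q$ nearly equal parts, where $q$ is a large constant, and give the new cuts radius $u\ell/k$. The inner vertices are the roundings of the points $p_\tau$ at these cuts. The sites are the roundings of $p_t$ for at most $k$ indices $t$ spread over the interval with gaps $O(\ell/k)$. Each site is labeled by a part containing its index.
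\end{enumerate}
If rule 1 does not apply, then both end cuts have radius less than $\ell$.
By~\eqref{eq:bilip}, such a link satisfies
\begin{equation}\label{eq:ends}
|a-p_{t_a}|\le\ell/u,\qquad|b-p_{t_b}|\le\ell/u,\qquad s=\Theta(\ell).
\end{equation}
In particular, for large $q$ the sides in rule 4 have the required lengths.

Call a link \emph{inner} if it reaches rule 3.
The interval of a child has between a constant fraction and $3/4$ of the length of its parent's interval.
Therefore every link has $s=O(\ell)$, we have $\sum_h\ell_h=O(Ln)$, and there are $O(n/k)$ inner links.

\begin{claim}[The play is legal]\label{cla:legal}
If $t\in[t_a,t_b]$ is unspoiled at $h$, then $T(h)$ contains every lattice point within distance $\frac\eps{16}\min(t-t_a,t_b-t)$ of $p_t$.
Consequently, the claims in rule 2 are allowed and every inner link is live.
\end{claim}
\begin{proof}
We use induction on the depth. The first link has territory $\Z^d$.
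Let $t$ be unspoiled at a child of $h$, and let $\delta$ be its distance to the nearest cut made by $h$.
It suffices to show that a point $y\in T(h)$ with $|y-p_t|\le\eps\delta/16$ is passed to that child.
For a split, this follows from~\eqref{eq:good}.
For a branch we have $\delta>u\ell/k$, so the site nearest to $y$ is within $\eps\delta/16+o(\delta)$ of $y$.
It is then within $\eps\delta/8+o(\delta)$ of $p_t$.
By~\eqref{eq:bilip}, its index is within $\delta/4+o(\delta)$ of $t$, so it has the right label.

In rule 2 we have $s=O(k)\le L$, so the fine cells are single points, and $p_t\in T(h)$ for every unspoiled $t$.
An inner link has an unspoiled index at distance at least $\ell/5$ from both ends.
Its territory thus contains a lattice ball of radius $\Omega(s)$ within distance $O(s)$ of $a$.
\end{proof}

We next measure how unpredictable the arc is at each position and scale.
Set $p_t=p_0$ for $t<0$ and $p_t=p_n$ for $t>n$.
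For $y\in Q$, let $t(y)\in[0,n]$ be the index of a nearest vertex of $G$.
A \emph{block} is a set $I=\{x,\dots,x+2^j-1\}$ with $x\in\Z$ and $1\le2^j\le2c_1n$, where the constant $c_1\ge4$ is chosen below.
We write $|I|=2^j$.
The block \emph{counts} $y$ if $t(y)\in I$ and $|y-p_{t(y)}|\le|I|$.
Define
\[
m(I)=\frac{|I|}{L^2}+\mu(\{y:I\text{ counts }y\}),\qquad
\varphi(I)=\ln\frac{L^2m(I)}{|I|},\qquad
v(I)=\frac{p_{x+|I|}-p_x}{|I|}.
\]
Let $\gamma=3u$.
The \emph{pieces} of $I$ are the consecutive blocks of length $\max(1,|I|/2^\gamma)$ which partition $I$.
With $I'$ a uniformly random piece, define
\[
e(I)=\Big(\varphi(I)-\E_{I'}\varphi(I')\Big)+\E_{I'}|v(I')-v(I)|^2 .
\]

The first term is a relative entropy.
Indeed, $m(I)\ge\sum_{I'}m(I')$.
Let $\nu$ give probability $m(I')/m(I)$ to each piece, and the remaining probability to an extra symbol $\bot$.
Let $U$ be uniform on the pieces.
Then the first term equals $\mathrm{KL}(U\|\nu)\ge0$.
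The standard inequality $\|\sqrt U-\sqrt\nu\|_2^2\le\mathrm{KL}(U\|\nu)$ gives
\begin{equation}\label{eq:hellinger}
\big|\sqrt{\nu(\mathcal E)}-\sqrt{U(\mathcal E)}\big|\le\sqrt{e(I)}\qquad\text{for every event }\mathcal E.
\end{equation}

\begin{claim}\label{cla:energy}
$\sum_Ie(I)=O(u^3n)$.
\end{claim}
\begin{proof}
Let $\Psi_j=\sum_{|I|=2^j}(\varphi(I)-|v(I)|^2)$.
Only the $O(n)$ blocks which meet $[0,n]$ contribute.
The points counted by $I$ lie in a ball of radius $O(|I|)$.
Since $J$ is $K$-regular, $0\le\varphi(I)=O(\log(KL))=O(u^2)$.
Also $|v(I)|\le\lambda$.
Hence $|\Psi_j|=O(u^2n)$.

The vector $v(I)$ is the mean of the vectors $v(I')$, so the second term of $e(I)$ is $\E|v(I')|^2-|v(I)|^2$.
Summing over all positions $x$ gives $\sum_{|I|=2^j}e(I)=\Psi_j-\Psi_{\max(j-\gamma,0)}$.
The sum over $j$ telescopes and leaves at most $2\gamma$ terms.
\end{proof}

A block $I$ \emph{fits} an inner link if $c_1\ell\le|I|<2c_1\ell$ and $I$ contains every integer within $c_1\ell/4$ of $t_a$.
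Every point $y$ of the window is within $O(\ell)$ of $p_{t_a}$, and hence so is $p_{t(y)}$.
By~\eqref{eq:bilip}, $|t(y)-t_a|=O(\ell)$.
We choose $c_1$ so large that a fitting block counts every point of the window.

\begin{claim}[Pivots are usually good]\label{cla:pivot}
Condition on the pivots of the proper ancestors of an inner link, and let $I$ fit the link.
Then its pivot fails to be good with probability $O(u^2e(I)+1/L)$.
\end{claim}
\begin{proof}
We may assume $e(I)\le u^{-2}$.
Write $v=v(I)$, and let $R$ be as in rule 3.
The pieces have length $\iota=O(R/u^2)=o(\ell)$.
For $t,t'\in I$, consider the run of pieces from the one containing $t$ to the one containing $t'$.
If the average of $|v(I')-v|^2$ over this run is $\theta^2$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:run}
|p_t-p_{t'}-(t-t')v|\le\theta\,(|t-t'|+2\iota)+4\lambda\iota .
\end{equation}
Applying Cauchy--Schwarz over all pieces instead bounds the left side by $|I|\sqrt{e(I)}+4\lambda\iota=o(\ell)$.
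Let $t_0=(t_a+t_b)/2$.
Together with~\eqref{eq:bilip} and~\eqref{eq:ends}, this yields
\begin{equation}\label{eq:flat}
b-a=\ell v+o(\ell),\qquad|v|\ge\frac\eps2-o(1),\qquad p_t=\frac{a+b}2+\frac{t-t_0}\ell(b-a)+o(\ell)\quad(t\in I).
\end{equation}

We first show that the window has mass $\Omega(m(I))$.
Consider the pieces within distance $c_2\ell$ of $t_0$, for a small constant $c_2$.
By~\eqref{eq:flat}, every point they count lies in the window.
They have $U$-measure $\Omega(1)$, so by~\eqref{eq:hellinger} they have $\nu$-measure $\Omega(1)$.
Since rule 1 did not apply, $m(I)\ge\ell/L$, and the terms $|I'|/L^2$ add up to $o(m(I))$.
So the window has $\mu$-mass $\Omega(m(I))=\Omega(\ell/L)$.

The window has $O(L^{3d})$ fine cells, and their estimates have total error $O(\ell/L^2)$.
Up to total variation distance $O(1/L)$, the pivot is therefore the rounding of a point $y$ drawn from the window in proportion to $\mu$.

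Call a piece \emph{rough} if it lies in a run of consecutive pieces over which $|v(I')-v|^2$ has average greater than $u^{-2}$.
The union of these runs is covered by a subfamily in which each piece lies in at most two runs.
So the rough pieces have $U$-measure at most $2u^2e(I)$.
By~\eqref{eq:hellinger}, the rough pieces and $\bot$ together have $\nu$-measure $O(u^2e(I))$.
The block $I$ counts the whole window, and the window has mass $\Omega(m(I))$.
Hence, except with probability $O(u^2e(I))$, the point $y$ is counted by a piece which is not rough.

In that case take $\tau=t(y)$.
Then $|z-p_\tau|\le\iota+ds/L^3\le R/u$.
Since $\|z-(a+b)/2\|_1\le s/10$, equation~\eqref{eq:flat} gives $|\tau-t_0|\le(0.1+o(1))\ell$.
If $|t-\tau|>R$, then~\eqref{eq:run} with $\theta\le1/u$ gives $(p_t-z)/(t-\tau)=v+o(1)$.
Now~\eqref{eq:good} follows from~\eqref{eq:flat}.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:target}.}
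At least $\ell_h$ blocks fit an inner link $h$.
For any outcome of the pivots, a block fits only $O(1)$ inner links.
This is because their intervals are nested or have disjoint interiors, and shrink geometrically.
Claims~\ref{cla:energy} and~\ref{cla:pivot} therefore give
\begin{equation}\label{eq:branch}
\E\sum_{h\text{ branches}}\ell_h\le O(u^2)\sum_Ie(I)+O(1/L)\cdot O(Ln)=O(u^5n).
\end{equation}

Consider the description length.
A default action contributes $O(s(h)/L)$ to $\Phi(\sigma,\pi_0)$, and any other action contributes $O(u^8s(h))$.
The root and the finishing links have total size $O(n)$.
By~\eqref{eq:branch}, the arc contributes $O(u^{13}n)$ in expectation.
The same bound holds for arcs with $n<k$.
The idle roots contribute $O(|J|)$ by Lemma~\ref{lem:basic}.
Since the values of $n$ sum to at most $4|J|$, the bound on $\Phi$ follows.

Consider now the gain.
Let $\mathcal R$ be the sum of the radii of all cuts of $G$.
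Adding the contributions of the root, the splits and the branches, we get
\[
\E\mathcal R=O(un/k)+O(u^2n/L^2+u^2n/k)+O(u^6n/k)=o(n).
\]
At most $3\mathcal R$ indices are ever spoiled.
To bound the stops caused by stretch, let $s^+(h)\ge s(h)$ be the total size of the children of an inner link $h$.
Since $\ell_h=O(s(h))$,
\[
\sum_{h\text{ finishes}}\ell_h\ln\str(h)=\sum_{h\text{ inner}}\ell_h\ln\frac{s^+(h)}{s(h)}\le O(1)\sum_{h\text{ inner}}\big(s^+(h)-s(h)\big)\le O(1)\sum_{h\text{ finishes}}s(h)=O(n).
\]
Choose $\beta$ so large that the links of stretch greater than $\beta$ have $\sum\ell_h\le\eps n/(2\lambda)$.

The intervals of the finishing links partition the edges of $G$.
Compared with $\gain(G)$, the play loses at most the following amounts:
\begin{itemize}
\item $O(\mathcal R)$ for displaced endpoints, for marked edges with a spoiled index, and for marked edges in links which stop because most of their indices are spoiled;
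\item $2\lambda n/L$ for marked edges in links which stop because they have few of them;
\item $\eps n$ for marked edges in links which stop because of their stretch;
\item $2\eps|G|$ for using lattice paths instead of segments, at the root and in links which stop.
\end{itemize}
The expected loss is at most $4\eps|G|$.
Summing over the arcs and using Lemma~\ref{lem:arcs} gives the bound on the gain.
Only marked edges are claimed, so no edge is claimed twice.
\qed

\subsection{Learning the Play by Multiplicative Weights}
A policy $\pi$ generates a random play.
Let $x_e(\pi)$ be the expected number of claims of the edge $e\in J$, and let $c(\pi)$ be the expected unclaimed length which is emitted.
Different roots may claim the same edge, and then the claims cancel.
To account for this, let $\psi(x)=x-x^2$ for $0\le x\le1$ and $\psi(x)=1-x$ for $x\ge1$.
This function is concave and $|\psi'|\le1$.
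Our objective is
\[
F(x,c)=\sum_{e\in J}|e|\,\psi(x_e)-c .
\]
Algorithm~\ref{alg:phase} describes one phase of the local search. The constant $c_3$ is fixed in the proof below.

\begin{algorithm}[ht]
\small
\caption{One Improvement Phase}\label{alg:phase}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} The join $J$ and the estimates $\hat\mu$.
\STATE Draw the pivots. Let $\eta:=u^{-14}$ and $N:=u^{28}$.
\FOR{$t:=0\to N-1$}
\STATE Give a claimed edge $e$ the reward $|e|\,\psi'(x_e(\pi_t))$, and an unclaimed emitted edge $e$ the reward $-|e|$.
\STATE For each node $h$ and action $\alpha$, let $q_t(h,\alpha)$ be the expected reward at and below $h$ when $h$ takes $\alpha$ and its descendants follow $\pi_t$. Obtain any $\hat q_t(h,\alpha)$ within $\eta s(h)$ of it.
\STATE Let $\pi_{t+1}(\alpha\mid h)$ be proportional to $\pi_t(\alpha\mid h)\exp(\eta\,\hat q_t(h,\alpha)/s(h))$.
\ENDFOR
\STATE Draw $t\in\{0,\dots,N-1\}$ with probability proportional to $(1+c_3\eta^2)^{-t}$, and draw a play from $\pi_t$.
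\STATE Return $J'$, the sum modulo two of $J$ and all emitted edges.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[One phase]\label{thm:phase}
Algorithm~\ref{alg:phase} returns an $O(L^3K)$-regular $Y$-join $J'$ with
\[
\E|J'|\le(1-\eps+34\eps^2)|J|+\eps|J^*| .
\]
It suffices that the random values used at the nodes, for the pivots and for the final play, come from two independent $O(L)$-wise independent families.
\end{theorem}
\begin{proof}
Regularity follows from Lemma~\ref{lem:basic}.

Fix the pivots and any play $\sigma$.
Let $V_t(h)=\sum_\alpha\pi_t(\alpha\mid h)q_t(h,\alpha)$, and let $V_t$ be the sum of $V_t(h)$ over the roots.
Let $V_t^\sigma$ be the total reward of $\sigma$ in iteration $t$.
The number $q_t(h,\sigma(h))$ is the reward emitted at $h$ plus the sum of $V_t(h')$ over the children $h'$ of $h$ in $\sigma$.
Telescoping gives
\begin{equation}\label{eq:difference}
\sum_{h\text{ reached by }\sigma}\big(q_t(h,\sigma(h))-V_t(h)\big)=V_t^\sigma-V_t .
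\end{equation}

Consider a node $h$ reached by $\sigma$.
Put $p_t=\pi_t(\sigma(h)\mid h)$ and $\xi_\alpha=\eta(\hat q_t(h,\alpha)-\hat q_t(h,\sigma(h)))/s(h)$.
By Lemma~\ref{lem:basic} we have $\xi_\alpha=O(\eta)$, and $\xi_{\sigma(h)}=0$.
Using $e^\xi\le1+\xi+\xi^2$, with $\alpha$ drawn from $\pi_t(\cdot\mid h)$, we get
\[
\ln\frac1{p_{t+1}}-\ln\frac1{p_t}=\ln\E_\alpha e^{\xi_\alpha}\le\frac\eta{s(h)}\big(V_t(h)-q_t(h,\sigma(h))\big)+c_3\eta^2(1-p_t)
\]
for a constant $c_3$.
The last term covers both $\xi_\alpha^2$ and the estimation error, since both vanish when $\alpha=\sigma(h)$.
Now $1-p_t\le\ln(1/p_t)$.
Multiply by $s(h)$, sum over $h$, and apply~\eqref{eq:difference}:
\[
\Phi(\sigma,\pi_{t+1})\le(1+c_3\eta^2)\,\Phi(\sigma,\pi_t)-\eta\,(V_t^\sigma-V_t).
\]
Divide by $(1+c_3\eta^2)^{t+1}$ and sum over $t$.
We have $\Phi\ge0$ and $\sum_{t<N}(1+c_3\eta^2)^{-t-1}\ge e^{-c_3}\eta^{-2}$.
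So the random index $t$ satisfies
\begin{equation}\label{eq:regret}
\E_t\,[V_t^\sigma-V_t]\le e^{c_3}\eta\,\Phi(\sigma,\pi_0).
\end{equation}

Now let $\sigma$ be the play of Lemma~\ref{lem:target}.
Let $x^\sigma\in\{0,1\}^J$ indicate its claims, and let $c^\sigma$ be its unclaimed length.
Then $F(\eps x^\sigma,\eps c^\sigma)\ge\eps\gain(\sigma)-\eps^2|J|$.
The rewards of iteration $t$ are the gradient of the concave function $F$ at $(x(\pi_t),c(\pi_t))$.
Hence
\[
F(\eps x^\sigma,\eps c^\sigma)-F(x(\pi_t),c(\pi_t))\le\eps\,(V_t^\sigma-V_t)+(1-\eps)(0-V_t).
\]
Apply~\eqref{eq:regret} to $\sigma$, and also to the play in which all roots do nothing, which has reward $0$ and $\Phi=O(|J|)$.
In expectation over $t$ and the pivots, the right side is at most $O(\eta u^{13}|J|)=o(|J|)$.
Therefore
\[
\E F(x(\pi_t),c(\pi_t))\ge\eps(|J|-|J^*|)-33\eps^2|J|-o(|J|).
\]

Finally, let $M_e$ be the number of claims of $e$ in the play drawn from $\pi_t$.
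Each root claims $e$ at most once, so $\E[M_e(M_e-1)]\le x_e^2$.
Hence
\[
\Pr[M_e\text{ is odd}]\ge\max\big(0,\E[M_e-M_e(M_e-1)]\big)\ge\psi(x_e).
\]
Adding the claimed edges to $J$ removes every $e$ with $M_e$ odd.
Adding the other emitted edges then increases the length by at most their total length.
So $\E|J'|\le|J|-\E F(x(\pi_t),c(\pi_t))$, as required.

Every expectation over pivots or plays, here and in Lemma~\ref{lem:target}, was a sum of terms which involve at most two paths of the game.
So $O(L)$-wise independence suffices.
\end{proof}

\section{Minimum-Cost Matching in the Dynamic Streaming Model}
In this section we write $\OPT$ for $\OPT(X)$.

\subsection{Offline Partition via Heavy Cells}
For a leader $Q$, let $\mathcal T_Q$ be the tree consisting of $Q$ and all cells $B\subsetneq Q$ with no heavy cell strictly between $B$ and $Q$.
Its leaves are heavy cells and unit cells.
With all sums taken modulo two, define
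\[
X_Q=\sum_{\substack{B\text{ odd}\\B=Q\text{ or }B\text{ a leaf of }\mathcal T_Q}}\{c(B)\},
\qquad
J_Q=\sum_{\substack{B\text{ odd}\\B\in\mathcal T_Q\setminus\{Q\}}}P\big(c(B),c(\mathrm{parent}(B))\big).
\]
The parity of a cell is the sum of the parities of its children, so $J_Q$ is an $X_Q$-join.

\begin{lemma}[Partition into regular instances]\label{lem:partition}
If the event of Lemma~\ref{lem:heavy} holds, then every $J_Q$ is $O(K_0)$-regular.
Moreover, with probability at least $0.99$ over the translation, $\mass(\top)=O(L\cdot\OPT)$, and the event of Lemma~\ref{lem:heavy} implies
\[
\sum_Q|J_Q|=O(L\cdot\OPT),\qquad\OPT\le\sum_Q\OPT(X_Q)\le(1+o(1))\OPT .
\]
\end{lemma}
\begin{proof}
Fix a cell $A\subseteq Q$.
The path of a cell $B$ lies in the parent of $B$.
There are $O(L)$ cells $B$ whose parent contains $A$, and each contributes $O(s_A)$ to the degrees in $A$.
Every other contributing cell $B$ lies strictly inside a child $A'$ of $A$, and $A'$ is not heavy because $B\in\mathcal T_Q$.
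These cells contribute $O(\mass(A'))=O(K_0s_A)$ for each $A'$.
This proves regularity.

Fix an optimal matching and draw its edges as segments.
Regard each cell as a half-open real cube with faces at half-integers.
Let $n_B$ be the number of segments which meet $B$ but are not contained in it.
On a level of side $s\le\Delta$, a segment $xy$ crosses $\|x-y\|_1/s$ grid hyperplanes in expectation.
If it crosses $j$ of them, it is counted by at most $2j$ cells of that level.
By Markov's inequality, with probability at least $0.99$,
\begin{equation}\label{eq:crossings}
\sum_Bn_Bs_B=O(L\cdot\OPT).
\end{equation}
An odd cell has $n_B\ge1$.
This bounds $\mass(\top)$, and hence $\sum_Q|J_Q|$.

The sets $X_Q$ add up to $X$ modulo two, so $\OPT\le\sum_Q\OPT(X_Q)$.
For the other direction, let $B$ be a heavy cell.
Take the at most $2n_B$ points where segments enter or leave $B$, and add $c(B)$ if $B$ is odd.
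This is a multiset of even size.
Among any $j\ge2$ points of a cube of side $s$, two are at distance $O(sj^{-1/d})$.
So repeatedly matching a closest pair gives a perfect matching of this multiset of length $O(s_Bn_B^{1-1/d})$.
We call it the \emph{patch} of $B$.

For a leader $Q$, take the parts of the optimal segments which lie in $Q$ and outside the heavy leaves of $\mathcal T_Q$.
Add the patches of these leaves, and the patch of $Q$ if $Q\ne\top$.
The set of odd-degree endpoints is exactly $X_Q$.
Over all $Q$, each part of a segment is used once and each patch at most twice.

By Lemma~\ref{lem:heavy},
\[
H:=\sum_{B\text{ heavy}}s_B\le\frac4{K_0}\sum_B\mass(B)\le\frac{4L\mass(\top)}{K_0}=O(L^{-d}\OPT).
\]
By H\"older's inequality and~\eqref{eq:crossings}, the patches have total length
\[
O\big(H^{1/d}(L\cdot\OPT)^{1-1/d}\big)=O(L^{-1/d}\OPT).\qedhere
\]
\end{proof}

\subsection{Improvement Phases via Local Programs}

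\begin{lemma}[Simulation of Algorithm~\ref{alg:phase}]\label{lem:simulate}
Let $J$ be a $K$-regular join in $Q$ whose edges at each point $v$ can be computed from the view of $v$.
Then a local program can run Algorithm~\ref{alg:phase} in $u^{28}+1$ further rounds, using $O(K+L^2)$-regular functions.
Afterwards, the edges of $J'$ at $v$ can be computed from the view of $v$.
\end{lemma}
\begin{proof}
The first round has one key for the degree function, whose answers, truncated at zero, are the estimates $\hat\mu$.
For each lattice vector $x$ with $0<|x|\le\lambda$, it also has a key for the indicator of $\{v,v+x\}\in J$.
The answers for these keys at unit cells reveal the edges of $J$.
The next seed defines the pivots, through a hash function applied to histories.

By Lemma~\ref{lem:basic}, there is a constant $c_4$ such that everything emitted at or below $h$ lies within distance $c_4s(h)$ of its anchor.
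Say that $h$ is \emph{close} to $v$ if $v$ is within this distance, both for $h$ and for each of its ancestors.
A history, with all coordinates written out, has $L^{O(1)}$ bits, and closeness can be read off from it.
The existence of $h$, its pivot and its set of actions depend on two kinds of data only.
The first is $\hat\mu$ at cells of side $\Omega(s(h')/L^3)$ within distance $O(s(h'))$ of the anchor of $h'$, where $h'$ is $h$ or an ancestor.
The second, needed only if $s(h)\le L$, is the edges of $J$ within distance $O(L)$ of the anchor of $h$.
If $h$ is close to $v$, all of this lies in the view of $v$.

Iteration $t$ takes one round, whose keys are the pairs $(h,\alpha)$.
Share the reward of each emitted edge equally between its endpoints, and let $f_{h,\alpha}(v)$ be the part of $q_t(h,\alpha)$ which $v$ receives.
It is zero if the key does not describe an action of a node close to $v$.
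By Lemma~\ref{lem:basic}, this function is $O(L^2)$-regular.
Its support is covered by $O(1)$ cells of side $\Theta(s(h))$ around the anchor.
Let $\hat q_t(h,\alpha)$ be the sum of the answers at these cells.
Its error is $O(\zeta s(h))\le\eta s(h)$.

It remains to check that $f_{h,\alpha}(v)$ can be computed from the view of $v$.
For every node $h'$ close to $v$, the view contains the answers defining $\hat q_0(h',\cdot),\dots,\hat q_{t-1}(h',\cdot)$.
So it determines $\pi_t(\cdot\mid h')$.
The probability that an edge at $v$ is emitted through a given history is a product of such numbers.
Enumerating the close histories gives $x_e(\pi_t)$ for every edge $e$ at $v$, and then $f_{h,\alpha}(v)$.
In the same way, once a fresh seed fixes the index $t$ and the play, enumeration finds all emitted edges at $v$.
\end{proof}

\begin{remark}
We have described real numbers as if they were exact.
Each quantity above is built from sums of at most $2^{L^{O(1)}}$ terms and products of $L^{O(1)}$ factors, and every policy gives every action probability at least $2^{-u^{O(1)}}$.
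So arithmetic and hash values with $L^{O(1)}$ bits change $f_{h,\alpha}(v)$ and $\E|J'|/|J|$ by less than $2^{-L^2}$.
The tolerance $\eta s(h)$ and the $o(|J|)$ term in the proof of Theorem~\ref{thm:phase} absorb these errors.
\end{remark}

\subsection{Streaming Algorithm for Minimum-Cost Matching}
We obtain the streaming algorithm by running repeated phases as the local program in Algorithm~\ref{alg:sketch}.

\begin{theorem}\label{thm:main}
For every $d\ge1$ and $\eps'\in(0,1)$ there is a constant $C$ and a one-pass algorithm with the following guarantee.
Given a stream of insertions and deletions which leaves a multiset of even size in $[\Delta]^d$, it returns a value in $(1\pm\eps')\OPT$ with probability at least $0.9$.
Its space in bits and its update time are at most $C\cdot2^{C(\log\log\Delta)^{31}}$.
The space includes the random bits and the workspace for decoding, and it does not depend on the length of the stream.
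\end{theorem}
\begin{proof}
Let $\eps=\eps'/4000$.
On a leader $Q$, the program starts from $J_Q$.
The edges of $J_Q$ at $v$ depend only on the records of the ancestors of $v$ and of their children, and these are in the view of $v$.
The program runs $T=\lceil(4/\eps)\ln L\rceil$ phases.
It outputs $w_Q(v)$, half the length of the edges of the final join at $v$.
Thus $W$ is the total length of the final joins.

By Lemma~\ref{lem:partition} and Theorem~\ref{thm:phase}, all the joins are $K$-regular for some $K=L^{O(T)}=2^{O(u^2)}$.
This is the assumption of Section~\ref{sec:offline}.
By Lemma~\ref{lem:simulate}, the program has $D=O(u^{29})$ rounds and bound $2^{O(u^2)}$.
Theorem~\ref{thm:framework} gives space and update time $2^{O(u^{31})}$.

For correctness, fix a translation for which Lemma~\ref{lem:partition} holds.
Consider the \emph{corrected} execution, in which every inaccurate answer is replaced by the exact sum.
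Condition on bits $\chi$ for which the event of Lemma~\ref{lem:heavy} holds.
The final join of $Q$ is an $X_Q$-join, so $W\ge\OPT$.
Since $1-\eps+34\eps^2\le1-\eps/2$, iterating Theorem~\ref{thm:phase} gives
\[
\E W\le\sum_Q\Big(\frac{1+\eps}{1-34\eps}\OPT(X_Q)+\frac{|J_Q|}{L^2}\Big)\le(1+60\eps)\OPT .
\]
By Markov's inequality applied to $W-\OPT$, we have $W\le(1+3000\eps)\OPT$ with probability at least $0.98$.

Now apply Theorem~\ref{thm:framework} with $Z=\OPT$.
With probability $1-o(1)$, the actual execution equals the corrected one and the algorithm returns a value in $(1\pm\eps)W$.
The total failure probability is at most $0.03+o(1)$.
Outside these events the result lies in $(1\pm\eps')\OPT$.
\end{proof}

\appendix
\section{Linear Space is Necessary in the Sliding Window Model}\label{sec:window}
Let the window size $w$ be even, and let all points lie in $\{1,2\}$.
The matching cost of the window is $0$ if it contains an even number of copies of the point $1$, and it is $1$ otherwise.
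So any multiplicative approximation reveals this parity.

In the INDEX problem, Alice has $w$ bits, and Bob must learn the $i$-th of them from a single message.
Success probability $2/3$ requires $\Omega(w)$ bits~\cite{KNR99}.
Alice encodes her bits as $w$ points, runs the algorithm on them, and sends its memory.
Bob appends $i-1$ copies of the point $2$ and asks for an estimate.
He then appends one more copy and asks again.
The two parities differ exactly when Alice's $i$-th point is $1$.
Hence a sliding window algorithm which succeeds with probability $0.9$ needs $\Omega(w)$ bits.

\end{document}
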